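\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[a4paper,total={6.5in,8.6in}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{construction}{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\hh}{\bar h}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ht}{ht}

\title{Point sets determining few directions have many points on a conic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Elekes from 1999. For all $K$ and $m$, every sufficiently large set of $n$ points in $\R^2$ which determines at most $Kn$ directions has $m$ points on a possibly degenerate conic. No assumption is made on the position of the points. The proof uses heights and the product formula to show that almost every triangle in a counterexample would have very many homothetic copies. An entropy argument then turns these copies into a rich line.
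\end{abstract}

\maketitle

\section{Introduction}

This paper is about planar point sets which determine a linear number of directions. For distinct $p,q\in\R^2$, let $d(p,q)\in\R\cup\{\infty\}$ be the slope of the line through $p$ and $q$. For a finite set $P\subset\R^2$, write
\[
D(P):=\{d(p,q):p,q\in P,\ p\neq q\}.
\]
Ungar \cite{Un} proved that $|D(P)|\geq |P|-1$ unless $P$ is collinear. Two quite different kinds of set satisfy $|D(P)|\ll|P|$.\footnote{We write $X\ll Y$, $Y\gg X$, $X=O(Y)$ or $Y=\Omega(X)$ if $X\leq CY$ for a constant $C$, and $X\asymp Y$ if $X\ll Y\ll X$. We also write $x_+=\max(x,0)$.}
\begin{itemize}
\item Progressions in the group of a conic. The points $(i,i^2)$ determine the slopes $i+j$, and the points $(2^i,2^{-i})$ determine the slopes $-2^{-i-j}$. Regular polygons also belong here.
\item Sets with few differences, such as grids and generalised arithmetic progressions. These have many collinear points.
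\end{itemize}

By a \emph{conic} we mean the zero set of a non-zero polynomial of degree at most two, so lines and pairs of lines are included. Elekes \cite{El3} conjectured that every large set with linearly many directions has many points on a conic. Our main result confirms this.

\begin{theorem}\label{thm:main}
For all $K\geq1$ and $m\in\mathbb N$ there is an $n_0$ with the following property. If $P\subset\R^2$ has $n\geq n_0$ points and $|D(P)|\leq Kn$, then some conic contains $m$ points of $P$.
\end{theorem}

The earlier results that we know of require further information about $P$. Elekes \cite{El3} treated points on the graph of a polynomial. Elekes and Szab\'o \cite{ES} treated points on an irreducible curve of bounded degree, and Raz, Sharir and de Zeeuw \cite{RSZ} made this quantitative. Solymosi \cite{So} treated points in convex position. For arbitrary sets, Konyagin, Passant and Rudnev \cite{KPR} describe even the first non-trivial case $m=6$ as wide open.

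Theorem \ref{thm:main} is qualitative, and we obtain no explicit value of $n_0$. Section \ref{sec:construction} shows that one cannot hope for more than $n^{O(1/\log K)}$ points on a conic.

\subsection{The connection with distinct angles}

Bhowmick, Roche-Newton and Warren \cite{BRW} recently proved that a set determining fewer than $n^{1+c}$ angles lies on a line or circle, apart from at most two points. For sets in general position, with no three points on a line and no four on a circle, the best known constructions have $O(n^2)$ angles. The simplest way to achieve this is to have $O(n)$ directions. The examples of this type in \cite{KPR} all lie on conics, and the authors ask how Elekes' conjecture is related to the angle problem. Theorem \ref{thm:main} shows that this way of producing few angles cannot avoid conics.

\begin{corollary}
For all $K$ and $m$, every sufficiently large set of $n$ points in general position with at most $Kn$ directions has $m$ points on a parabola, a hyperbola or a non-circular ellipse.
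\end{corollary}

Indeed, a circle or a degenerate conic contains at most four points of such a set.

\subsection{A sketch of the proof of Theorem \ref{thm:main}}

Suppose that $P$ has $O(n)$ directions and no rich conic. The main task is to show that almost every triangle of $P$ has more than $n^{19/20}$ homothetic copies in $P$. If this fails, then two slopes of a triangle often leave many choices for the third.

We place $P$ in a number field and measure how close two slopes are at each of its places. By the product formula, the total closeness of two distinct slopes is the sum of their heights. In particular, its average for a random pair does not depend on how the two slopes are correlated.

If two slopes of a triangle are close at some place, then either the third is close to both, or one side is short. The determinant method shows that short sides matter little, because few of our points lie on any curve. Two choices for the third slope therefore inherit the coincidences of the first two slopes, and they also have chance coincidences of their own. The product formula leaves no room for both. After an extremal choice of the set of slopes, we deduce that almost all of the height comes from discs which contain a positive proportion of the slopes. Large sets of slopes are then equidistributed at most places, as roots of unity are.

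The real order of the slopes supplies the contradiction. It gives many homothetic copies of a few four-point configurations. Equidistribution forces the linear equation attached to one of these to have many solutions of small height, which is impossible.

Once the homothetic triangles are available, an entropy form of the Szemer\'edi--Trotter theorem produces a large set of homotheties which has small doubling and nearly preserves $P$. The orbits of a homothety are collinear, and so we find a rich line.

\section{Some pre-processing via rigid bipartite graphs}

From here until the end of Section \ref{sec:main} we suppose that Theorem \ref{thm:main} fails for some $K$ and some $m\geq6$. There is then a sequence of sets $P$, with $n=|P|\to\infty$, such that
\begin{equation}\label{standing}
|D(P)|\leq Kn\quad\text{and no conic contains $m$ points of $P$.}
\end{equation}
In particular, every line contains fewer than $m$ points of $P$. After a rotation, all slopes are finite. For fixed $n$ these conditions are first order, so by Tarski's transfer principle we may assume that all coordinates are real algebraic numbers.

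The notation $o(1)$ refers to this sequence. Implied constants may depend on $K$, $m$, the sequence and the fixed parameters of a lemma. A \emph{homothety} is a map $x\mapsto\lambda x+c$ of $\R^2$ with $\lambda\neq0$. We will twice use the following two facts.
\begin{itemize}
\item The homotheties of finite order are the identity and the point reflections, and a product of two different point reflections has infinite order.
\item A homothety of infinite order has at most one fixed point, and all of its other orbits are infinite and collinear.
\end{itemize}

Our first lemma is a form of a theorem of Bolker and Roth \cite{BR}.

\begin{lemma}\label{lem:rigid}
Let $A,B\subset\R^2$ be disjoint sets, neither contained in a conic. Suppose that a map $p\mapsto\tilde p$ from $A\cup B$ to $\R^2$ satisfies $\det(p-q,\tilde p-\tilde q)=0$ for all $p\in A$ and $q\in B$. Then it has the form $\tilde p=\lambda p+c$.
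\end{lemma}

\begin{proof}
Subtracting the equations for $q$ and $q'$ shows that $\det(q'-q,\tilde p)$ is an affine function of $p\in A$. Since $B$ is not collinear, we have $\tilde p=Mp+c$ on $A$ for some matrix $M$. For each $q\in B$, the polynomial $\det(x-q,Mx+c-\tilde q)$ has degree at most two and vanishes on $A$, so it is zero. Its quadratic part shows that $M$ is a scalar $\lambda$, and its linear part then shows that $\tilde q=\lambda q+c$.
\end{proof}

Let $E$ be a set of at most $N$ slopes. A \emph{$\theta$-dense graph} will mean a set $\Gamma$ of at least $\theta N^2$ ordered pairs of distinct points, with slopes in $E$, taken from a set $Q\subseteq P$ with $|Q|\leq N$. A \emph{$J$-star} in $\Gamma$ is a tuple $(p,q_1,\dots,q_J)$ of distinct points such that every $(p,q_i)$ belongs to $\Gamma$.

\begin{lemma}\label{lem:stars}
Fix $\theta>0$ and $J\geq m$, and let $N$ be sufficiently large. There is a list of $O(N)$ homothety classes of $(J+1)$-tuples, depending only on $P$, $E$, $\theta$ and $J$, with the following property. Every $\theta$-dense graph contains $\Omega(N^2)$ $J$-stars whose classes are in the list, and no two of which share an ordered pair $(p,q_i)$.
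\end{lemma}

\begin{proof}
Let $R=\lceil4m/\theta\rceil$ and let $s$ be a large constant. Split $E$ into at most $2N/s$ \emph{windows} $W$, each consisting of at most $s$ consecutive slopes. Choose disjoint bounded open intervals $I_W\supset W$ whose left endpoints $a_W$ are not in $D(P)$.

Call $p\in Q$ \emph{heavy} for $W$ if more than $Rs$ points $r\in Q$ have $d(p,r)\in I_W$. This happens for at most $N^2/(Rs)$ pairs $(p,W)$. For each of them, delete the at most $2ms$ elements of $\Gamma$ which involve $p$ and have slope in $W$. At least $\theta N^2/2$ elements remain.

For each $W$, order $Q$ by the value of $y-a_Wx$. Suppose that $(p,q)$ remains, that $d(p,q)\in W$, and that $r$ lies between $p$ and $q$ in this order. As $a$ increases from $a_W$ to $d(p,q)$, the values of $y-ax$ at $p$ and $q$ meet. The value at $r$ must meet one of them on the way, so $d(p,r)$ or $d(q,r)$ lies in $I_W$. Hence there are at most $2Rs$ such points $r$.

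Cover the ordering by blocks of at most $6Rs$ consecutive points, starting a new block every $3Rs$ points. Each remaining pair can be assigned to its window and to one block containing both of its points. This divides the pairs into at most $2N^2/(Rs^2)$ groups, each of size at most $(6Rs)^2$. Therefore $\Omega(N^2)$ groups have at least $\theta Rs^2/8$ elements. If $s$ is large, the K\H{o}v\'ari--S\'os--Tur\'an theorem gives a product $A\times B$ with $|A|=|B|=J$ inside each of these groups. Take one $J$-star from each product.

The $J^2$ slopes of such a product lie in one window, so there are $O(N)$ possibilities for them. By \eqref{standing} and Lemma \ref{lem:rigid}, they determine the product up to homothety.
\end{proof}

\begin{lemma}\label{lem:curves}
Fix $\theta>0$ and $\Delta\in\mathbb N$, and let $N$ be sufficiently large. Then the second points of the pairs in a $\theta$-dense graph do not all lie on a curve of degree at most $\Delta$.
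\end{lemma}

\begin{proof}
Suppose that they lie on such a curve $Y$. Replacing $\theta$ by $\theta/\Delta$, we may assume that $Y$ is irreducible over $\mathbb C$. It contains $\Omega(N)$ points of $P$, so it is not a line. Lemma \ref{lem:stars}, with $J>\Delta^2$, gives $\Omega(N)$ stars in one homothety class. A homothety between two of these maps $J$ points of $Y$ into $Y$, so it preserves $Y$ by B\'ezout's theorem. The group of homotheties preserving $Y$ thus has more than two elements, and so it has an element of infinite order. Then $Y$ contains infinitely many collinear points, which is a contradiction.
\end{proof}

\section{Finding a good set of directions}

A \emph{triangle} is an ordered triple $(p,q,r)$ of non-collinear points of $P$. Its \emph{shape} is the triple $(d(p,q),d(p,r),d(q,r))$, which determines it up to homothety. Put $t=n^{1/20}$, and call a triangle \emph{rare} if at most $n/t$ triangles have its shape.

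\begin{proposition}\label{prop:rare}
Under the assumption \eqref{standing}, there are $o(n^3)$ rare triangles.
\end{proposition}

The proof ends in Section \ref{sec:large}. Until then we suppose, after passing to a subsequence, that there are $\Omega(n^3)$ rare triangles. By the \emph{atoms} of a random variable we mean the probabilities of its individual values.

\begin{lemma}\label{lem:select}
Along a subsequence, there is a set $\cT$ of rare triangles, closed under permuting vertices, with the following properties. Let $E$ be the set of its slopes and let $N=|E|$. Let $(d_1,d_2,d_3)$ be the shape of a uniformly random element of $\cT$, and let $\nu$ be the law of $d_1$.
\begin{enumerate}
\item[(a)] We have $N\gg t$ and $|\cT|\gg nN^2$. Each side of a triangle of $\cT$ is a side of $\Omega(N)$ triangles of $\cT$.
\item[(b)] We have $\nu(a)\asymp1/N$ for all $a\in E$. The atoms of $(d_1,d_2)$ are $O(1/N^2)$, and those of $(d_1,d_2,d_3)$ are $O(1/(tN^2))$.
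\item[(c)] Every $f:E\to\R$ satisfies $\Var_\nu f\ll\E(f(d_1)-f(d_2))^2$.
\item[(d)] Uniformly over $C\subseteq E$ with $|C|\leq Nt^{-1/4}$, we have $\Pr[d_1,d_2,d_3\in C]\leq o(1)\nu(C)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $C$ of slopes, let $R(C)$ count the rare triangles with all three slopes in $C$. Then
\[
R(C)\leq m^2n|C|^2\qquad\text{and}\qquad R(C)\leq n|C|^3/t.
\]
Call an integer $j\geq0$ admissible if, along some subsequence, there are non-empty sets $E_0$ with $|E_0|\leq Knt^{-j/4}$ and $R(E_0)\geq\theta n|E_0|^2$ for a fixed $\theta>0$. By assumption, $0$ is admissible. Any such $E_0$ has at least $\theta t$ elements, so there is a largest admissible $j$. Pass to the corresponding subsequence and put $N_0=|E_0|$. As $j+1$ is not admissible,
\begin{equation}\label{extremal}
R(C)\leq o(1)n|C|^2\quad\text{uniformly for }|C|\leq N_0t^{-1/4}.
\end{equation}

For a permutation-invariant set $\cT$ of rare triangles with slopes in $E_0$, let $e(\cT)$ be the number of unordered pairs which occur as sides, and define
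\[
X(\cT)=|\cT|-\frac{\theta N_0}{m}e(\cT).
\]
The set of all these triangles has $e\leq mnN_0/2$, and hence $X\geq\theta nN_0^2/2$. Choose a non-empty $\cT$ which maximises $X(\cT)/N^{3/2}$, where $N$ is its number of slopes. Then
\[
m^2nN^2\geq X(\cT)\geq\tfrac12\theta nN_0^{1/2}N^{3/2},
\]
so $N\gg N_0$ and $X(\cT)\asymp|\cT|\asymp nN^2$. If a side lay in fewer than $\theta N_0/m$ triangles, deleting them would increase $X$. This proves (a).

Let $C\subseteq E$ have $xN$ elements. The triangles of $\cT$ with all slopes in $C$ share no side with those having all slopes in $E\setminus C$. By maximality, the number of triangles of neither kind is at least
\[
\big(1-x^{3/2}-(1-x)^{3/2}\big)X(\cT)\gg\min(x,1-x)|\cT|.
\]
Taking $|C|=1$ gives $\nu(a)\gg1/N$. The upper bounds in (b) hold because at most $m^2n$ triangles have two prescribed slopes and at most $n/t$ rare triangles have three. The last display now says that $\Pr[d_1\in C,d_2\notin C]\gg\min(\nu(C),1-\nu(C))$. Cheeger's inequality for reversible chains \cite{SJ} turns this into (c). Finally, (d) follows from \eqref{extremal}, (a) and (b).
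\end{proof}

We keep this notation. The \emph{link} of a point $p$ is the graph formed by the edges $qr$ with $(p,q,r)\in\cT$. A non-empty link has at most $mN$ vertices and minimum degree $\Omega(N)$. Each of its components therefore has $\Omega(N)$ vertices, $\Omega(N^2)$ edges and bounded diameter. By Lemma \ref{lem:curves}, a curve of bounded degree contains $o(N)$ vertices of a link, uniformly in the curve and the link.

\section{Heights and cells}

Let $F$ be a number field containing the coordinates of $P$. For each place $v$ of $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and let $\mathbb C_v$ be a complete algebraically closed extension of $F_v$. \emph{Every sum over $v$ carries the weights $[F_v:\mathbb Q_v]/[F:\mathbb Q]$.} Thus, for $x\in F^*$, the product formula and the Weil height read
\[
\sum_v\log|x|_v=0,\qquad \Ht(x)=\sum_v(\log|x|_v)_+=\frac12\sum_v\big|\log|x|_v\big|.
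\]
Put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise, so that $\sum_v\epsilon_v=1$.

At each place, take a closed disc in $\mathbb C_v$ of least radius among those of $\nu$-measure greater than $1/2$. Choose $g_v\in SL_2(\mathbb C_v)$ which acts on slopes as an affine map taking this disc to the unit disc. For all but finitely many $v$ we can and do take $g_v=1$. Let $\|x\|_v$ be the Euclidean norm of $g_vx$ if $v$ is archimedean, and its maximum norm otherwise. For distinct slopes $a,b\in F$, represented by vectors $x,y\in F^2$, define
\[
G_v(a,b)=-\log\frac{|\det(x,y)|_v}{\|x\|_v\|y\|_v}\geq0,\qquad h(a)=\sum_v\log\|x\|_v.
\]
The function $e^{-G_v}$ is the chordal metric, which is an ultrametric when $\epsilon_v=0$. For distinct points, put $L_v(p,q)=\log\|p-q\|_v$. The product formula gives
\begin{equation}\label{product}
\sum_vG_v(a,b)=h(a)+h(b),\qquad\sum_vL_v(p,q)=h(d(p,q)).
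\end{equation}
If a triangle $(p,q,r)$ has shape $(a,b,c)$, then computing its area in two ways gives the sine rule
\begin{equation}\label{sine}
L_v(p,r)-L_v(q,r)=G_v(a,b)-G_v(a,c).
\end{equation}

Let $\hh=\sum_a\nu(a)h(a)$. By \eqref{product}, at most one slope has negative height, and its absolute value is at most every other height. Hence $\sum_a\nu(a)|h(a)|\ll\hh$. For independent samples $b,b'$ from $\nu$, it follows that
\begin{equation}\label{indep}
\sum_v\E\big[G_v(b,b');\,b\neq b'\big]=(2+o(1))\hh.
\end{equation}
At an archimedean place, the Riemann sphere is covered by $O(1)$ sets of chordal diameter $1/2$. The expectation at that place is therefore $\Omega(1)$, and so $\hh\gg1$.

\begin{lemma}\label{lem:heights}
Every $a\in E$ satisfies $|h(a)|\ll\hh$. If $q$ and $r$ lie in one component of the link of $p$, then $\sum_v|L_v(p,q)-L_v(p,r)|\ll\hh$.
\end{lemma}

\begin{proof}
Write $a=d(p,q)$, where $q$ is in the link of $p$. By the minimum degree condition and the Cauchy--Schwarz inequality, the link contains $\Omega(N^3)$ triples $(r,r',q')$ in which both $r$ and $r'$ are adjacent to both $q$ and $q'$. Discard the $O(N^2)$ triples for which $q,r,r'$ are collinear. For a random remaining triple, the slope of each of
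\[
qr,\quad qr',\quad pr,\quad pr',\quad q'r,\quad q'r',\quad pq'
\]
has atoms $O(1/N)$. We may therefore fix a triple for which these seven slopes satisfy $|h|\ll\hh$. Let $\Sigma_v$ be $\epsilon_v$ plus the sum of $G_v$ over all pairs of distinct slopes among them, so that $\sum_v\Sigma_v\ll\hh$.

By \eqref{sine}, both $L_v(p,r)$ and $L_v(p,r')$ are at most $L_v(p,q')+O(\Sigma_v)$. The same bound follows for $L_v(r,r')$ by the triangle inequality. It then follows for $L_v(q,r)$ by \eqref{sine} in the triangle $qrr'$, and for $L_v(p,q)$ by the triangle inequality. Summing over $v$ gives $h(a)\ll\hh$. The lower bound comes from \eqref{product}.

For adjacent $q$ and $r$, the second claim now follows from \eqref{sine} and \eqref{product}. The general case follows because components have bounded diameter.
\end{proof}

We next express $G_v$ through a measure $\omega_v$ on subsets of $\mathbb P^1(\mathbb C_v)$, which we call \emph{cells}. Each cell $C$ comes with an enlargement $C^+$.
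\begin{itemize}
\item If $\epsilon_v=0$, then the relation $G_v>s$ is an equivalence relation for each $s>0$. The cells of level $s$ are its classes, and $\omega_v$ is counting measure on these, integrated against $ds$. We put $C^+=C$.
\item If $\epsilon_v=1$, identify $\mathbb P^1(\mathbb C)$ with the unit sphere, so that points at angular distance $\phi$ have $G_v=-\log\sin(\phi/2)$. The cells are the caps of angular radius $\varrho<\pi/2$, and $d\omega_v=dA\,d\varrho/(\pi\sin^3\varrho)$, where $dA$ is area measure for the centre. The cap $C^+$ has the same centre and four times the radius.
\end{itemize}

\begin{lemma}\label{lem:cells}
For distinct slopes $a,b,c$ we have
\begin{enumerate}
\item[(i)] $\omega_v\{C:a,b\in C\}=G_v(a,b)$,
\item[(ii)] $\omega_v\{C:a,b\in C,\ c\notin C\}\ll(G_v(a,b)-G_v(a,c))_++\epsilon_v$,
\item[(iii)] $\omega_v\{C:a,b\in C^+\}\ll G_v(a,b)+\epsilon_v$,
\item[(iv)] $\omega_v\{C:\nu(C)>1/2\}\ll\epsilon_v$.
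\end{enumerate}
\end{lemma}

\begin{proof}
If $\epsilon_v=0$, then (i), (ii) and (iii) are immediate. Suppose that $\epsilon_v=1$, and regard the sphere as the boundary of hyperbolic $3$-space with origin $o$. Caps correspond to half-spaces not containing $o$, and $\omega_v$ is the invariant measure on hyperbolic planes. By Crofton's formula \cite{Ro}, the measure of the planes separating two points is their distance. The planes separating $o$ from both $x$ and $y$ therefore have measure $\frac12(|ox|+|oy|-|xy|)$. As $x\to a$ and $y\to b$ along rays from $o$, this tends to $G_v(a,b)$, which proves (i).

Write $\phi$ for angular distance. A cap counted in (ii) or (iii) has radius $\varrho\gg\phi(a,b)$, and its centre lies in a set of area $O(\varrho^2)$. Integrating gives (iii). In (ii) the area is also $O(\varrho\,\phi(a,c))$, and we use this bound for $\varrho>\phi(a,c)$.

For (iv), work in the coordinate given by $g_v$. Consider a non-archimedean cell, or a cap whose radius is below a small absolute constant. Either it misses the closed unit disc, or it lies in a disc of radius less than one. In both cases its $\nu$-measure is at most $1/2$. The remaining caps have measure $O(1)$.
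\end{proof}

From now on we discard all cells containing fewer than two elements of $E$, and we put $\omega=\sum_v\omega_v$. For every remaining cell, $\Pr[b,b'\in C,\ b\neq b']\asymp\nu(C)^2$. So \eqref{indep} gives
\begin{equation}\label{total}
\int\nu(C)^2\,d\omega\ll\hh.
\end{equation}

Fix a small $\mu>0$. A cell is \emph{small} if $\nu(C^+)\leq\mu$, and \emph{large} otherwise. We always take $n$ sufficiently large in terms of $\mu$, and implied constants do not depend on $\mu$ unless this is indicated. Lemma \ref{lem:cells}(iii) and \eqref{indep} give
\begin{equation}\label{largemass}
\omega(\text{large cells})\ll\mu^{-2}\hh.
\end{equation}

Let $U_v(a)$ be the union of the small cells at $v$ which contain $a$. Then
\begin{equation}\label{union}
\nu(U_v(a))\leq\mu.
\end{equation}
Indeed, non-archimedean cells containing $a$ are nested. In the archimedean case, $U_v(a)\subseteq C^+$ for any one of these cells $C$ whose radius is at least two thirds of the supremum.

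\section{Applying the determinant method}

For a cell $C$, define
\[
\rho(C)=\Pr[d_1,d_2\in C],\qquad\xi(C)=\Pr[d_1,d_2\in C,\ d_3\notin C].
\]
This section shows that a small cell which contains two slopes of a triangle usually contains the third.

\begin{lemma}\label{lem:det}
We have $\int_{\mathrm{small}}\xi\,d\omega\ll\mu^{1/2}\hh$.
\end{lemma}

\begin{proof}
Let $(p,q,r)$ be the random triangle. Condition on $p$ and on the component $X$ of its link which contains $q$ and $r$. The law of $(q,r)$ is then at most a constant times the uniform law on $X^2$. Fix $q_0\in X$ and put $\ell_v=L_v(p,q_0)$. For distinct $q,r\in X$ define
\[
\varphi_v(q,r)=(\ell_v-L_v(q,r))_+,
\]
and put $\varphi_v(q,q)=0$. Let $X_v(r)$ be the set of $q\in X$ with $d(p,q)\in U_v(d(p,r))$. By \eqref{union}, it contains a proportion $O(\mu)$ of $X$. By Lemma \ref{lem:cells}(ii) and \eqref{sine}, it is enough to bound
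\[
\sum_v\E\big[\varphi_v(q,r)+|L_v(p,r)-\ell_v|+\epsilon_v;\ q\in X_v(r)\big],
\]
where $q$ and $r$ are now independent and uniform in $X$. The last two terms contribute $O(\mu\hh)$ by Lemma \ref{lem:heights}.

For the first term, put $k=\binom{\Delta+2}2$ and $M=\lfloor k/2\rfloor$. Here $\Delta\asymp\mu^{-1/2}$ is an integer chosen so that every $X_v(r)$ has proportion at most $1/M$. Take independent uniform points $\sigma_1,\dots,\sigma_k\in X$. Let $V$ be the determinant whose $i$th row lists the monomials of degree at most $\Delta$ in the coordinates of $\sigma_i-p$. A curve of degree at most $\Delta$ contains $o(N)$ points of $X$. Exposing the rows one at a time, we see that $V\neq0$ with probability $1-o(1)$.

The determinant is invariant under $SL_2$, and it is homogeneous of some degree $\kappa\leq k\Delta$. At the place $v$, replace $\sigma_i-p$ by $z_i=g_v(\sigma_i-p)/c$, where $|c|_v=e^{\ell_v}$. Put $R_i=\max(1,\|z_i\|)$. The $i$th row has norm at most $e^{O(\Delta)\epsilon_v}R_i^\Delta$. If $\|z_i-z_j\|\leq1$, then the difference of rows $i$ and $j$ satisfies this bound with an extra factor $\|z_i-z_j\|$. Subtracting earlier rows from later ones and applying Hadamard's inequality gives
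\[
\log|V|_v\leq\kappa\ell_v+\sum_{i=1}^k\Big(\Delta|L_v(p,\sigma_i)-\ell_v|+O(\Delta)\epsilon_v-\max_{j<i}\varphi_v(\sigma_j,\sigma_i)\Big),
\]
where an empty maximum is zero. When $V\neq0$, the product formula and Lemma \ref{lem:heights} yield
\begin{equation}\label{vander}
\sum_{i=1}^k\sum_v\max_{j<i}\varphi_v(\sigma_j,\sigma_i)\ll k\Delta\hh.
\end{equation}

When $V=0$, the left side is still $O_\Delta(\hh)$. To see this, let $q,r\in X$ be distinct. The triangle inequality through $p$ gives $\sum_v(L_v(q,r)-\ell_v)_+\ll\hh$, while \eqref{product} gives $\sum_v(L_v(q,r)-\ell_v)\geq-O(\hh)$. Hence $\sum_v\varphi_v(q,r)\ll\hh$.

So \eqref{vander} holds in expectation. Keeping the terms with $i>M$, we obtain
\[
\sum_v\E\max_{j\leq M}\varphi_v(\sigma_j,r)\ll\Delta\hh.
\]
Now fix $v$ and $r$, and consider the event that exactly one of $\sigma_1,\dots,\sigma_M$ lies in $X_v(r)$. This shows that
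\[
\E\max_{j\leq M}\varphi_v(\sigma_j,r)\geq M(1-1/M)^{M-1}\,\E[\varphi_v(q,r);\ q\in X_v(r)].
\]
The first term therefore contributes $O(\Delta\hh/M)=O(\mu^{1/2}\hh)$.
\end{proof}

\section{The case of small cells}

For random variables $Z$ and $u$, a \emph{copy of $u$ over $Z$} is a variable $u'$ which, given $Z$, is independent of $u$ and has the same law. We will use the simple bound
\begin{equation}\label{collision}
\Pr[u=u']\leq\sum_z\max_a\Pr[Z=z,\ u=a].
\end{equation}

\begin{lemma}\label{lem:small}
We have $\int_{\mathrm{small}}\nu(C)^2\,d\omega\ll\mu^{1/2}\hh$.
\end{lemma}

\begin{proof}
The law of $(d_1,d_2)$ has bounded density with respect to $\nu\otimes\nu$. The weak regularity lemma of Frieze and Kannan \cite{FK} therefore gives a partition $\Pi$ of $E$ into $O_\mu(1)$ parts with the following property. For every set $C$, the function $f_C=\E_\nu[1_C\mid\Pi]$ satisfies
\begin{equation}\label{regular}
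|\rho(C)-\E f_C(d_1)f_C(d_2)|\leq\mu^3.
\end{equation}

Let $Z$ consist of $d_1$, $d_2$ and the part of $\Pi$ containing $d_3$. Let $\nu_Z$ be the law of $d_3$ given $Z$, and let $d_3'$ be a copy of $d_3$ over $Z$. By \eqref{collision} and Lemma \ref{lem:select}(b), we have $\Pr[d_3=d_3']\ll_\mu1/t$.

Call a small cell \emph{tiny} if $|C\cap E|\leq Nt^{-1/4}$, and \emph{medium} otherwise. By \eqref{total} and \eqref{largemass}, the cells which are not tiny have total measure $O(t^{1/2}\hh)$. Applying \eqref{product} to $(d_3,d_3')$ and to $(d_1,d_2)$, we find that
\begin{equation}\label{budget}
\int_{\text{not tiny}}\E\,\nu_Z(C)^2\,d\omega\leq(2+o(1))\hh,\qquad\int\rho\,d\omega=2\hh.
\end{equation}
We compare the two integrands on each kind of cell.

\emph{Large cells.} Jensen's inequality, \eqref{regular} and Lemma \ref{lem:select}(c) give, for a constant $c>0$,
\[
\E\,\nu_Z(C)^2\geq\E_\nu f_C^2=\E f_C(d_1)f_C(d_2)+\tfrac12\E\big(f_C(d_1)-f_C(d_2)\big)^2\geq\rho(C)-\mu^3+c\Var_\nu f_C.
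\]

\emph{Medium cells.} The event that $d_1,d_2\in C$ is determined by $Z$. On this event we use $x^2\geq2x-1$, and on its complement we use the Cauchy--Schwarz inequality. Since $\rho(C)\ll\nu(C)^2\leq\mu\nu(C)$, this gives
\[
\E\,\nu_Z(C)^2\geq\rho(C)-2\xi(C)+\big(\nu(C)-\rho(C)\big)^2\geq\rho(C)-2\xi(C)+\tfrac14\nu(C)^2.
\]

\emph{Tiny cells.} Lemma \ref{lem:select}(d) gives $\rho(C)\leq\xi(C)+o(1)\nu(C)^2$. By Lemma \ref{lem:det} and \eqref{total}, we have $\int_{\mathrm{tiny}}\rho\,d\omega\ll\mu^{1/2}\hh$.

Substituting these estimates into \eqref{budget}, and using Lemma \ref{lem:det} and \eqref{largemass}, we conclude that
\[
\int_{\mathrm{large}}\Var_\nu f_C\,d\omega+\int_{\mathrm{medium}}\nu(C)^2\,d\omega\ll\mu^{1/2}\hh.
\]
In particular, $\int_{\mathrm{small}}\rho\,d\omega\ll\mu^{1/2}\hh$. Moreover, \eqref{regular} gives $\rho(C)\leq\nu(C)^2+\Var_\nu f_C+\mu^3$. Therefore
\begin{equation}\label{largecarry}
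\int_{\mathrm{large}}\nu(C)^2\,d\omega\geq\big(2-O(\mu^{1/2})\big)\hh.
\end{equation}
On the large cells, the event $b=b'$ accounts for only $o(\hh)$ of this integral. Comparing with \eqref{indep} shows that the small cells contribute $O(\mu^{1/2}\hh)$ to that identity, which proves the lemma.
\end{proof}

\section{The case of large cells}\label{sec:large}

Lemma \ref{lem:small} implies that every diffuse distribution of slopes resembles $\nu$.

\begin{lemma}\label{lem:equi}
Let $u\in E$ be a random slope with atoms $O(1/N)$. Let $Z$ be a random variable such that a copy $u'$ of $u$ over $Z$ satisfies $\Pr[u=u']=o(1)$. Let $\nu_Z$ be the law of $u$ given $Z$. Then, for each fixed small $\mu$,
\[
\int_{\mathrm{small}}\Pr[u,u'\in C,\ u\neq u']\,d\omega\ll\mu^{1/2}\hh,\qquad\int_{\mathrm{large}}\E|\nu_Z(C)-\nu(C)|\,d\omega=o(\hh).
\]
\end{lemma}

\begin{proof}
Let $b,b'$ be samples from $\nu$, independent of each other and of everything else. By \eqref{product} and Lemma \ref{lem:heights}, the integral of
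\[
\Pr[u,u'\in C,\ u\neq u']-2\Pr[u,b\in C,\ u\neq b]+\Pr[b,b'\in C,\ b\neq b']
\]
over all cells is $o(\hh)$. On a large cell, this expression equals $\E(\nu_Z(C)-\nu(C))^2+o(1)$. On a small cell, its negative term is $O(\nu(C)^2)$. Lemma \ref{lem:small} and \eqref{largemass} now give the first claim, together with
\[
\int_{\mathrm{large}}\E(\nu_Z(C)-\nu(C))^2\,d\omega\ll\mu^{1/2}\hh.
\]
A large cell remains large when $\mu$ is decreased, so for fixed $\mu$ the left side is in fact $o(\hh)$. The second claim follows from the Cauchy--Schwarz inequality and \eqref{largemass}.
\end{proof}

We need the following special case of a theorem of Bombieri and Zannier \cite{BZ}.

\begin{theorem}[Bombieri, Zannier]\label{thm:BZ}
There are absolute constants $c_0,C_0>0$ such that, for all non-zero algebraic numbers $\alpha$ and $\beta$, the equation $\alpha x+\beta y=1$ has at most $C_0$ solutions in non-zero algebraic numbers with $\Ht(x)+\Ht(y)\leq c_0$.
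\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
There are $\Omega(n)$ points $\sigma$ with a non-empty link. Apply Lemma \ref{lem:stars} to each link, with $J=3m$ and with $mN$ in place of $N$. From each star, keep the centre $p$ and three points $q_1,q_2,q_3$ for which the slopes $d(p,q_i)$ are distinct. Choose $(\sigma,p,q_1,q_2,q_3)$ uniformly from the resulting $\Omega(nN^2)$ configurations. Put
\[
w=d(p,\sigma),\qquad u_i=d(q_i,\sigma),
\]
and let $Z$ consist of $w$ and the homothety class of $(p,q_1,q_2,q_3)$. The list in Lemma \ref{lem:stars} is the same for every link, so there are $O(N)$ classes and $Z$ takes $O(N^2)$ values.

For each $i$, the triangle $(p,q_i,\sigma)\in\cT$ determines the configuration. Its law is therefore at most a constant times the uniform law on $\cT$. The variable $Z$ determines two of its slopes, and $(Z,u_i)$ determines its shape. By Lemma \ref{lem:select}(b), both $Z$ and $(w,u_i)$ have atoms $O(1/N^2)$, while $(Z,u_i)$ has atoms $O(1/(tN^2))$. By \eqref{collision}, Lemma \ref{lem:equi} applies to each $u_i$.

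\smallskip
\emph{Step 1: numbers of small height.} Apply the homothety which takes $(p,q_1,q_2,q_3)$ to a fixed representative of its class, defined over $F$ and with $p=0$. Then $\sigma=\lambda e$, where $e=(1,w)$. The numbers $\gamma_i=\det(q_i,e)$ are non-zero and are determined by $Z$.

Let $\lambda'$ be a copy of $\lambda$ over $Z$, and let $u_i'$ be the slope of $\lambda'e-q_i$. Then $u_i=u_i'$ exactly when $\lambda=\lambda'$, which has probability $o(1)$. We have
\[
\det(\lambda e-q_i,\lambda'e-q_i)=(\lambda-\lambda')\gamma_i,\qquad\det(\lambda e-q_i,e)=-\gamma_i.
\]
When $\lambda\neq\lambda'$, it follows that
\[
G_v(u_i,u_i')-G_v(u_i,w)-G_v(u_i',w)=\log|\gamma_i|_v-\log|\lambda-\lambda'|_v-2\log\|e\|_v.
\]
Define
\[
\psi_i(C)=\E\Big[1_{\lambda\neq\lambda'}\Big(1_C(u_i)1_C(u_i')-1_C(w)\big(1_C(u_i)+1_C(u_i')\big)\Big)\Bigm|Z\Big].
\]
By Lemma \ref{lem:cells}(i),
\[
\Pr[\lambda\neq\lambda'\mid Z]\cdot\log|\gamma_i/\gamma_1|_v=\int(\psi_i-\psi_1)\,d\omega_v.
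\]

Lemmas \ref{lem:small} and \ref{lem:equi} give $\int_{\mathrm{small}}\E|\psi_i|\,d\omega\ll\mu^{1/2}\hh$. Lemma \ref{lem:equi} and \eqref{largemass} give
\[
\int_{\mathrm{large}}\E\big|\psi_i(C)-\nu(C)^2+2\cdot1_C(w)\nu(C)\big|\,d\omega=o(\hh),
\]
and the function being compared with $\psi_i$ does not depend on $i$. Since $\mu$ can be arbitrarily small, we obtain
\[
\E\big[\Pr[\lambda\neq\lambda'\mid Z]\,\Ht(\gamma_i/\gamma_1)\big]=o(\hh).
\]
With probability $1-o(1)$, both $\gamma_2/\gamma_1$ and $\gamma_3/\gamma_1$ therefore have height $o(\hh)$. This accounts for $\Omega(N^2)$ values of $Z$. So we can fix one class and a set $E'\subseteq E$ of size $\Omega(N)$ such that the functions $x(w)=\gamma_2/\gamma_1$ and $y(w)=\gamma_3/\gamma_1$ satisfy
\begin{equation}\label{smallheight}
\Ht(x(w))+\Ht(y(w))=o(\hh)\quad\text{uniformly for }w\in E'.
\end{equation}
No two of the vectors $q_i$ are parallel. Hence $x$ is a M\"obius transformation of $w$. Also $q_1=\alpha q_2+\beta q_3$ with $\alpha\beta\neq0$, and so $\alpha x(w)+\beta y(w)=1$.

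\smallskip
\emph{Step 2: $\hh$ is bounded.} For distinct $a,a',b,b'\in E'$, let $W_v$ be the measure of the cells at $v$ which contain $a$ and $a'$ but neither $b$ nor $b'$. Put
\[
s_v=G_v(a,a')-\max\big(G_v(a,b),G_v(a,b')\big),\qquad\chi=\frac{(a-b)(a'-b')}{(a-a')(b-b')}.
\]
Lemma \ref{lem:cells}(ii) gives $W_v\ll(s_v)_++\epsilon_v$. If $s_v>\epsilon_v$, then the triangle inequality for the chordal metric gives
\[
G_v(a',b')\leq G_v(a,b')+\epsilon_v,\qquad G_v(b,b')\geq\min\big(G_v(a,b),G_v(a,b')\big)-\epsilon_v.
\]
In that case
\[
\log|\chi|_v=G_v(a,a')+G_v(b,b')-G_v(a,b)-G_v(a',b')\geq s_v-2\epsilon_v.
\]
Thus $\sum_vW_v\ll\Ht(\chi)+1$. The cross ratio $\chi$ is unchanged when $x$ is applied to the four slopes, so \eqref{smallheight} gives $\sum_vW_v\leq o(\hh)+O(1)$.

Now average over the four slopes, with $\mu$ a small constant. Apply Lemma \ref{lem:equi} with $u$ uniform on $E'$ and $Z$ constant. By Lemma \ref{lem:cells}(iv) and \eqref{largecarry}, the average of $\sum_vW_v$ is at least
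\[
\int_{\mathrm{large}}\nu(C)^2(1-\nu(C))^2\,d\omega-o(\hh)\geq\tfrac14\hh-O(1).
\]
Hence $\hh\ll1$.

\smallskip
By \eqref{smallheight}, the equation $\alpha x+\beta y=1$ now has $\Omega(N)$ solutions of height $o(1)$. Since $N\to\infty$, this contradicts Theorem \ref{thm:BZ}.
\end{proof}

\section{Proof of main result}\label{sec:main}

From the preceding sections we retain only \eqref{standing} and Proposition \ref{prop:rare}. We use the Szemer\'edi--Trotter theorem \cite{ST} in the following form, together with its dual: for $k\geq2$, at most $O(M^2/k^3+M/k)$ lines contain $k$ or more points of a set of size $M$. We also need a result of Sanders \cite{Sa}.

\begin{theorem}[Sanders]\label{thm:sanders}
Let $A=A^{-1}$ be a finite non-empty subset of a group with $|A^2|\leq C|A|$, and let $k\in\mathbb N$. Then there is a symmetric set $T$ containing the identity such that $T^k\subseteq A^4$ and $|T|\gg_{C,k}|A|$.
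\end{theorem}

Write $\Ent$ for Shannon entropy. Let $\cG$ be a non-empty set of at most $n^{5/2}$ homotheties. Take $g\in\cG$ and $r\in P$ independent and uniform, and put $\sigma=gr$. Define
\[
I(\cG)=\Ent(\sigma)-\log n\geq0,\qquad\Phi(\cG)=\log|\cG|-4I(\cG).
\]
Given $\sigma$, the homothety $g$ is uniform on $\cG_\sigma=\{g\in\cG:\sigma\in gP\}$. Since $\Ent(\sigma\mid g)=\log n$, we have
\begin{equation}\label{cost}
\E\log|\cG_\sigma|=\log|\cG|-I(\cG).
\end{equation}

\begin{lemma}\label{lem:halving}
We have $\E\,I(\cG_\sigma)\leq\frac12I(\cG)+O(\log(2+I(\cG)))$.
\end{lemma}

\begin{proof}
Write $I=I(\cG)$. Let $\sigma'=gr'$, where $r'$ is another independent uniform point of $P$. Then
\[
\Ent(\sigma,\sigma')=2\log n+I+\E\,I(\cG_\sigma).
\]
If $\sigma\neq\sigma'$, the slope of the line through them lies in $D(P)$.

The law $\pi$ of $\sigma$ satisfies $\pi\leq1/n$. For $i\geq0$, let $S_i=\{x:2^{-i-1}<n\pi(x)\leq2^{-i}\}$, so that $|S_i|\leq M_i:=2^{i+1}n$. The non-empty classes have $M_i\leq2n^{7/2}$. The index $i$ of the class containing $\sigma$ has $\E\,i\leq I/\log2$. Its entropy is therefore at most $\log(2+I)+O(1)$.

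Call a line \emph{exceptional} if it contains more than $M_i^{1/2}$ points of $S_i$ for some $i$. By the Szemer\'edi--Trotter theorem there are $O(n^{7/4})$ such lines. Each contains fewer than $m$ points of $gP$. Hence the probability that $\sigma$ and $\sigma'$ coincide or span an exceptional line is $O(n^{-1/4})$, and this event contributes $O(1)$ to the entropy.

Summing over the other lines with slope in $D(P)$, we claim that
\[
\sum_\ell|\ell\cap S_i|^2\ll n^{1/2}M_i^{3/2}.
\]
Put $k_0=(M_i/n)^{1/2}$. The lines with at most $k_0$ points contribute at most $k_0KnM_i$. For larger $k$, the lines with about $k$ points contribute $O(M_i^2/k)$, and we sum dyadically. This proves the claim.

By the Cauchy--Schwarz inequality, these lines carry $O(n^{1/2}(M_iM_j)^{3/4})$ pairs from $S_i\times S_j$. Revealing the two indices first, we obtain
\[
\Ent(\sigma,\sigma')\leq2\log n+\tfrac32I+2\log(2+I)+O(1).\qedhere
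\]
\end{proof}

\begin{lemma}\label{lem:growth}
Fix $\alpha>0$, and let $A$ be the set of homotheties $g$ with $|gP\cap P|\geq\alpha n$. Then $|A^jP|\ll_{\alpha,j}n$ for every $j\geq0$.
\end{lemma}

\begin{proof}
We use induction on $j$. Consider the $O(n^2)$ lines which meet $A^jP$ and have slope in $D(P)$. If $g\in A^j$ and $a\in A$, then $gaP$ shares at least $\alpha n$ points with $gP\subseteq A^jP$. Every point of $gaP$ is joined to these points by at least $(\alpha n-1)/m$ of our lines. By the Szemer\'edi--Trotter theorem, only $O(n)$ points lie on so many lines.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first find a set for which $\Phi$ is large. Choose a uniform pair of distinct points $p,q\in P$ and an independent uniform point $r\in P$. Let $d=d(p,q)$, and let $g$ be the homothety with $gp=0$ and $gq=(1,d)$. Given $d$, this homothety is uniform on a set $\cG^d$ of size at most $mn$. By \eqref{standing}, we have $\Ent(d)=\log n+O(1)$, and so $\E\log|\cG^d|=\log n+O(1)$.

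By Proposition \ref{prop:rare}, with probability $1-o(1)$ the triple $(p,q,r)$ is a triangle which is not rare. Such triangles have at most $tn^2$ shapes, and the shape determines $(d,gr)$. Hence $\E\,I(\cG^d)\leq(1/20+o(1))\log n$. It follows that $\Phi(\cG^d)\geq\frac12\log n$ for some $d$.

For a given $P$, the function $\Phi$ takes finitely many values. Let $\cG$ maximise it. By \eqref{cost} and Lemma \ref{lem:halving},
\[
\Phi(\cG)\geq\E\,\Phi(\cG_\sigma)\geq\log|\cG|-3I(\cG)-O(\log(2+I(\cG))),
\]
and so $I(\cG)\ll1$. For independent uniform $g_1,g_2\in\cG$, Jensen's inequality then gives
\[
\E|g_1P\cap g_2P|=n^2\sum_x\pi(x)^2\geq ne^{-I(\cG)}\gg n.
\]
Define $A$ as in Lemma \ref{lem:growth}, with $\alpha$ a sufficiently small constant. Then $A=A^{-1}$, and $g_2^{-1}g_1\in A$ with probability $\Omega(1)$. Therefore
\[
|A|\gg|\cG|\geq e^{\Phi(\cG)}\geq n^{1/2}.
\]

A homothety is determined by the images of two points, so Lemma \ref{lem:growth} gives $|A^2|\ll n^2$. The same lemma gives $I(A^2)\ll1$. By the maximality of $\cG$, we conclude that $|A^2|\ll e^{\Phi(\cG)}\ll|A|$.

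Let $C$ be an integer constant with $|A^4P|\leq Cn$, and put $k=2Cm$. Theorem \ref{thm:sanders} gives a set $T$ containing the identity, with $T^{2k}\subseteq A^4$ and $|T|\to\infty$. The set $T^2$ contains a homothety $g$ of infinite order. The $k$ sets $gP,g^2P,\dots,g^kP$ all lie in $A^4P$. Some point $x$ which is not fixed by $g$ therefore lies in at least $k(n-1)/(Cn)\geq m$ of them. The corresponding points $g^{-i}x$ are distinct collinear points of $P$. This contradicts \eqref{standing} and completes the proof.
\end{proof}

\section{Construction with no very rich conic}\label{sec:construction}

In the structure theorem for angles \cite{BRW}, almost the whole set lies on one curve. The following example shows that nothing of this strength holds for directions.

\begin{construction}
For all positive integers $k$ and $M$, there is a set of $n=M^k$ points which determines at most $2^kn$ directions and has at most $2^{k-1}n^{1/k}$ points on any conic.
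\end{construction}

\begin{proof}
Let $P$ be the image of the box $\{1,\dots,M\}^k$ under a linear map to $\R^2$ with algebraically independent coefficients. Then $|P|=n$ and $|D(P)|\leq|P-P|\leq2^kn$.

Suppose that the image of a subset $X$ of the box lies on a conic. This is expressed by the vanishing of integer polynomials in the coefficients of the map, so every linear image of $X$ in the plane lies on a conic. We show by induction on $k$ that this property forces $|X|\leq2^{k-1}M$. The case $k=1$ is trivial.

For $k\geq2$, use the map $x\mapsto(x_1,f(x))$, where the linear form $f$ is injective on the box. If the resulting conic contains no vertical line, then $|X|\leq2M$. Otherwise it is a union of at most two lines. A non-vertical line contains at most $M$ points of the image, and a vertical line contains at most $2^{k-2}M$ by induction.
\end{proof}

\section*{AI involvement and sources of ideas}

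This paper was written by an AI system, with \cite{BRW} as its starting point.

The closest precedent for Sections 3 to 7 is OpenAI's proof of the weak pinned distance conjecture \cite{OA}. The plan of applying the product formula to cells at every place, removing small cells by an extremal choice, and proving a variance estimate for the rest is borrowed from that work, although none of its results are used. Lemma \ref{lem:equi} is in the spirit of the equidistribution theorems of Bilu \cite{Bi} and of Favre and Rivera-Letelier \cite{FR}. Lemma \ref{lem:det} uses the determinant method of Bombieri and Pila \cite{BP}, in the manner of the inverse sieve theorems of Helfgott and Venkatesh \cite{HV} and Walsh \cite{Wa}.

Solymosi \cite{So} also passes to small dense pieces of an arrangement, as we do in Lemma \ref{lem:stars}. Composing affine maps which nearly preserve a set goes back to Elekes \cite{El1}. Optimising an entropy functional and testing it by conditioning is modelled on Gowers, Green, Manners and Tao \cite{GGMT}.

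\end{document}
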